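\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[bbgreekl]{mathbbol}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[subsubsection]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Prism}{{\mathbbl{\Delta}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Ga}{\mathbf{G}_{\mathrm{a}}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\mc}[1]{\mathscr{#1}}
\newcommand{\dR}{\mathrm{dR}}
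\newcommand{\ab}{\mathrm{ab}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\SL}{\Sigma_\Lambda}
\newcommand{\HL}{H_{\Prism_\Lambda}}
\newcommand{\HZ}{H_{\Prism_\Z}}
\newcommand{\isomto}{\stackrel{\sim}{\longrightarrow}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frob}{Frob}

\title{A Tate theorem for prismatization over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We enlarge Gurney's prismatization of $\Spec(\Z)$ to the stack of all degree one divisors on the big Witt vectors, and we extend integral prismatic cohomology to this stack. The resulting vector bundles, taken without any Frobenius or Galois structure, determine the semisimplified $\ell$-adic cohomology of a smooth projective scheme up to a finite extension of $\Q$. For abelian schemes we prove an integral analogue of the Tate conjecture: the maps between the bundles $H^1$ are computed by the homomorphisms defined over the maximal abelian extension of $\Q$.
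\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction} Let $X$ be a smooth proper scheme over $\Z[1/N]$. For each prime $p\nmid N$, the work of Drinfeld \cite{Dr} and Bhatt--Lurie \cite{BL1, BL2} realises the prismatic cohomology of $X$ as a perfect complex on a $p$-adic formal stack $\Sigma_p$. Using the big Witt vectors $W$, Gurney \cite{Gu} assembled these into a single perfect complex $\HZ(X)$ on a stack $\Sigma_\Z\subset W/W^\times$. Its rationalisation is the Hodge filtered de Rham cohomology of $X_\Q$.

One would like a cohomology theory over $\Z$ to do more than collect the local theories. It should remember the motive of $X$, and maps between cohomology groups should come from geometry, as in the conjectures of Hodge and Tate. This article proves results of that kind, after replacing $\Sigma_\Z$ by a larger stack with a simpler definition.

Call $\xi\in W(R)$ \emph{primitive} if $W(k)/\xi$ is a field for every map from $R$ to an algebraically closed field $k$.\footnote{For $p$-typical Witt vectors, conditions of this kind define the primitive elements of degree one in \cite{FF} and \cite{Dr}, and the animated prisms of \cite{BL2}.} We set \[\SL:=W_{\mathrm{prim}}/W^\times.\] Gurney's stack is the part of $\SL$ where the first ghost component is nilpotent. On $\SL$ any ghost component is allowed to vanish.

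\begin{theo*} The complex $\HZ(X)$ extends naturally to a perfect complex $\HL(X)$ on the component $\SL[1/N]$ of $\SL\times\Spec(\Z[1/N])$ defined in \textup{(\ref{subsec:component})}. If the Hodge cohomology of $X$ is torsion-free then the cohomology sheaves $\HL^i(X)$ are vector bundles.
\end{theo*}

The next two theorems regard $\HL^i(X)$ as a bare vector bundle. No filtration, Frobenius or Galois action is kept.

\begin{theo*} Let $X$ and $Y$ be smooth and projective over $\Z[1/N]$, with torsion-free Hodge cohomology. If $\HL^i(X)$ and $\HL^i(Y)$ are isomorphic then there is a number field $K$ such that, for every prime $\ell$, the representations $H^i(X_{\Qb}, \Q_\ell)$ and $H^i(Y_{\Qb}, \Q_\ell)$ of $\Gal(\Qb/K)$ have isomorphic semisimplifications.
\end{theo*}

For abelian schemes we can compute all the maps, and this is our main result. Write $\Q^{\ab}$ for the maximal abelian extension of $\Q$ and $\Z^{\ab}$ for its ring of integers.

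\begin{theo*} For all abelian schemes $A$ and $B$ over $\Z[1/N]$ there is a natural isomorphism \[\bigl(\Hom(A_{\Q^{\ab}}, B_{\Q^{\ab}})\otimes_\Z \Z^{\ab}[1/N]\bigr)^{\Gal(\Q^{\ab}/\Q)}\isomto \Hom(\HL^1(B), \HL^1(A)).\] In particular, $\HL^1(A)$ and $\HL^1(B)$ are isogenous if and only if $A$ and $B$ are isogenous over $\Q^{\ab}$. The maps which commute with the prismatic Frobenius at every $p\nmid N$ form the submodule $\Hom(A, B)[1/N]$.
\end{theo*}

Thus vector bundles on $\SL$ see an abelian scheme over $\Q^{\ab}$, and the Frobenius maps provide the descent to $\Q$ through the Artin symbol. The corresponding statement for $\Sigma_\Z$ is false; see (\ref{rema:sigma-z}).

Both theorems rest on the shape of $\SL$. Over $\Q$ it has one component for each integer $d\geq 1$, and the components indexed by $d$ and $dp$ meet in characteristic $p$. A map of bundles therefore gives a $\Q$-linear map $s_d$ on de Rham cohomology for every $d$, and we show that the crystalline Frobenius at $p$ carries $s_{dp}$ to $s_d$. Since the $s_d$ are rational and filtered, Frobenius acts on their span with eigenvalues which are roots of unity. This gives the second theorem.

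For the third theorem one must show that these roots of unity, as functions of $p$, are Dirichlet characters. The closest earlier result is due to Bost \cite{Bost} (see also \cite[\S 7.4]{An} and \cite{ABB}). It says that a map between the de Rham cohomologies $H^1$ of two abelian varieties is algebraic if it commutes with Frobenius at almost all primes, as predicted by Ogus \cite{Og}. Tang \cite{Ta} extends this to sets of rational primes of density one, and points out the lack of a version for powers of Frobenius. As we only obtain commutation with a power, we use a transcendence argument at a single prime instead. Its antecedents are discussed in (\ref{rema:transcendence}), and the relation of $\SL$ to the Habiro ring in (\ref{rema:habiro}).

The article is arranged as follows.

Section \ref{sec:prelim} fixes notation and states the facts about prismatic cohomology that we use.

Section \ref{sec:stack} describes $\SL$, and Section \ref{sec:prismatization} constructs $\HL(X)$ and proves the first theorem.

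Section \ref{sec:maps} relates maps of vector bundles to the crystalline Frobenius and proves the second theorem.

Section \ref{sec:transcendence}, which can be read on its own, contains the transcendence argument. The third theorem is deduced in Section \ref{sec:tate}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

\subsubsection{Stacks} Stacks are taken for the fpqc topology on discrete rings. A perfect complex on a stack is a family of perfect complexes $M(R)$, indexed by its affine points and compatible with base change. For quasi-ideals $I\to \mc{R}$ and the ring stacks $\Cone(I\to \mc{R})$ we follow \cite[\S 1.1]{Gu}. If $x$ is a section of $\mc{R}$ we write $\Cone(x)$ for the cone of multiplication by $x$.

\subsubsection{Witt vectors}\label{subsec:witt} We write $W_n$ for the quotient of $W$ indexed by the divisors of $n$, and $W^{(p)}$ for the $p$-typical Witt vectors. The ghost, Frobenius and Verschiebung maps are $g_n$, $F_n$ and $V_n$, and on $W^{(p)}$ we put $F=F_p$ and $V=V_p$. Over $\Z_{(p)}$ there is a decomposition \[W\isomto \prod_{(m,p)=1} W^{(p)}: \xi\mapsto (\xi_m)_m,\] where $\xi_m$ has ghost components $g_m(\xi), g_{mp}(\xi), \ldots$. The ghost map $W_n(R)\to \prod_{d|n}R$ is integral with nil kernel \cite[\S 8]{Bo}. In particular, a Witt vector is a unit if all of its ghost components are.

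\subsection{Reminders on prismatic cohomology} Let $X$ be smooth and proper over $\Z[1/N]$.

\subsubsection{The integral theory}\label{subsec:gurney} The cohomology of $X^{\Prism_\Z}\to\Sigma_\Z$ commutes with base change, and defines a perfect complex $\HZ(X)$ on $\Sigma_\Z\times\Spec(\Z[1/N])$. Over $\Spf(\Z_p)$, the map $\xi\mapsto\xi_1$ identifies $\Sigma_\Z$ with $\Sigma_p$ and $\HZ(X)$ with the prismatic cohomology $H_{\Prism_p}(X)$ \cite[5.5.1, 5.5.2]{Gu}.

Over $\Q$, the function $t=g_1(\xi)$ identifies $\Sigma_\Z$ with $\widehat{\A}^1/\Gm$, and $g_1:\Cone(\xi)\to\Cone(t)$ is an isomorphism. By \cite[2.3.2]{Gu} and Hodge degeneration, the $i$th cohomology sheaf is then the vector bundle \[\Rees(H)=\sum_a t^{-a}\Fil^aH[t], \qquad H=H^i_{\dR}(X_\Q).\] We denote by $\can: H\to\Rees(H)$ the inclusion. It remains injective modulo $t^r$ when $r>i$.

\subsubsection{The $p$-adic theory}\label{subsec:p-adic} For $p\nmid N$ we use the following results from \cite[Theorem 1.8]{BS}, \cite[\S 3]{BL1}, \cite{BL2} and \cite[\S\S 2.5--2.6]{Bh}.
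\begin{enumerate}
\item The map $F:\Cone(\xi)\to\Cone(F\xi)$ induces the Frobenius $\varphi: F^*H_{\Prism_p}(X)\to H_{\Prism_p}(X)$. It has an inverse up to a power of the ideal generated by $g_1(\xi)$.
\item The element $\xi=p-[u]$ defines a flat cover $\Spf(\Z_p[[u]])\to\Sigma_p$.
\item Let $\mc{Q}$ be the quasi-ideal $W^{(p)}[F]\oplus VW^{(p)}\to W^{(p)}$, and let $\Ga^\sharp$ be the divided power hull of the origin in $\Ga$. Then $g_1$ identifies $W^{(p)}[F]$ with $\Ga^\sharp$, and the maps \[\Cone(\Ga^\sharp\to\Ga)\stackrel{g_1}{\longleftarrow}\Cone(\mc{Q})\stackrel{F}{\longrightarrow}\Cone(p)\] are isomorphisms. They identify the fibre of $H_{\Prism_p}(X)$ at $\xi=p\in W^{(p)}(\Z_p)$ with the de Rham cohomology of $X_{\Z_p}$, and $\varphi$ with the crystalline Frobenius $\varphi_p$.
\item Evaluating $H_{\Prism_p}(X)$ on the prism $A_{\mathrm{inf}}$ and tensoring with $\mathbf{C}_p^\flat$ gives $R\Gamma(X_{\mathbf{C}_p},\F_p)\otimes\mathbf{C}_p^\flat$. This is functorial for morphisms defined over the integers of $\mathbf{C}_p$.
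\end{enumerate}

\section{The stack $\SL$}\label{sec:stack} Here we establish a flatness property of $\SL$ and describe its restrictions to $\Spec(\Q)$ and $\Spf(\Z_p)$.

\subsection{Primitive elements}

\subsubsection{Geometric points}\label{subsec:points} Let $k$ be an algebraically closed field and let $\xi\in W(k)$. In characteristic zero, $\xi$ is primitive when exactly one of its ghost components vanishes. In characteristic $p$, it is primitive when one factor $\xi_m$ is $p$ times a unit and all the other factors are units. The vanishing ghost components are then $g_m, g_{mp}, g_{mp^2},\ldots$.

The primitive elements form a subsheaf $W_{\mathrm{prim}}\subset W$ which is stable under $W^\times$, and $\SL$ is the quotient stack. Our assertions about points of $\SL$ will be fpqc local, so we always represent points by elements $\xi$. We put $h_n=\prod_{d|n}g_d$.

\begin{lemm}\label{lemm:flat} Let $\xi\in W(R)$ be primitive.
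\begin{enumerate}
\item The element $h_n(\xi)$ is nilpotent for some $n$.
\item Let $h$ be a product of ghost components with $h(\xi)=0$. Then $\xi$ is the image of a primitive element $\xi_0\in W(R_0)$, where $R_0$ is flat over $\Z$ and $h(\xi_0)=0$.
\end{enumerate}
In particular, a section of a vector bundle on $\SL$ which vanishes over $\Q$ is zero.
\end{lemm}
\begin{proof} (i) The sets $V(g_d(\xi))$ cover $\Spec(R)$. By compactness of the constructible topology, finitely many of them do.

(ii) Call a geometric point of the scheme $W$ \emph{bad} if $W(k)/\xi$ is neither zero nor a field. We claim that the bad points make up the union of the following closed sets:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $V(g_a,g_b)$, where $a/b$ is not an integral power of a prime;
\item the locus in characteristic $p$ where the first two Witt coordinates of some $\xi_m$ vanish;
\item the closure of $V(g_a,g_{ap^s})_\Q$, where $s\geq1$.
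\end{enumerate}
By (\ref{subsec:points}), the only thing to check is that the points of (c) in characteristic $p$ are bad. Write $a=mp^i$ with $p\nmid m$, and write $F^i\xi_m=[x]+Vw$. Then \begin{equation}g_a(\xi)=x \quad\text{ and }\quad g_{ap^s}(\xi)=x^{p^s}+p\,g_{p^{s-1}}(w).\label{eq:ghosts}\end{equation} So $x$ and $g_{p^{s-1}}(w)$ vanish on (c), and its points in characteristic $p$ lie in (b).

Each of these sets comes from some $W_n$, and so is defined by finitely many functions $a_1,\ldots,a_r$. These generate the unit ideal of $R$. Let $R_0$ be obtained from $\mc{O}(W)/(h)$ by adjoining, for each of the sets, variables $y_1,\ldots,y_r$ subject to $\sum a_iy_i=1$. Then $R_0$ maps to $R$ and the tautological element of $W(R_0)$ is primitive. The ring $R_0$ is ind-smooth over $\mc{O}(W)/(h)$, which is flat over $\Z$ because the polynomial $h$ is non-zero modulo every prime.
\end{proof}

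\subsection{Local description of $\SL$} Write $\Sigma^{(d)}\subset\SL$ for the substack on which $g_d(\xi)$ is nilpotent.

\begin{prop}\label{prop:local} The following statements hold.
\begin{enumerate}
\item We have $\Sigma^{(1)}=\Sigma_\Z$, and $F_d$ maps $\Sigma^{(d)}$ to $\Sigma_\Z$.
\item The stack $\SL\times\Spec(\Q)$ is the disjoint union of the $\Sigma^{(d)}_\Q$, and $F_d:\Sigma^{(d)}_\Q\to(\Sigma_\Z)_\Q$ is an isomorphism.
\item The stack $\SL\times\Spf(\Z_p)$ is the disjoint union of the $\Sigma^{(m)}\times\Spf(\Z_p)$ for $m$ prime to $p$. The map $\xi\mapsto\xi_m$ identifies the $m$th piece with $\Sigma_p$.
\end{enumerate}
\end{prop}
\begin{proof} By \cite[4.2.1]{Gu}, the inclusion of Gurney's distinguished elements in $W\times_{\A^1}\widehat{\A}^1$ is a flat affine monomorphism. An element with $g_1(\xi)$ nilpotent is therefore distinguished as soon as it is so at every geometric point. Now (i) follows by comparing (\ref{subsec:points}) with \cite[4.2.4]{Gu}.

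For a $\Q$-algebra $R$, the sets $V(g_d(\xi))$ are disjoint and finitely many of them cover $\Spec(R)$. So they are open and closed. On the $d$th one all other ghost components are units, which gives (ii). The same argument with the factors $\xi_m$ gives (iii).
\end{proof}

\subsubsection{Inverting $N$}\label{subsec:component} We let $\SL[1/N]$ be the open and closed substack of $\SL\times\Spec(\Z[1/N])$ on which $h_n(\xi)$ is nilpotent for some $n$ prime to $N$. On it $g_d(\xi)$ is a unit whenever $d$ is not prime to $N$. Thus $\Cone(\xi)$ is unchanged if $W$ is replaced by its direct factor $W_{(N)}$ indexed by the integers prime to $N$.

\begin{rema}\label{rema:habiro} Let $r>1$ be squarefree, and let $\Z_{(r)}$ be obtained by inverting the primes not dividing $r$. By Dwork's lemma there is a Witt vector over $\Z_{(r)}[q]$ whose $n$th ghost component is the cyclotomic polynomial $\Phi_{rn}(q)=\Phi_r(q^n)$ if $n$ divides a power of $r$, and is $1$ otherwise. It is primitive modulo any product of these polynomials. Hence $\SL$ receives a map from one of Habiro's cyclotomic completions \cite{Ha}, with $\Sigma^{(d)}$ corresponding to the roots of unity of order $rd$. Gluing such neighbourhoods along Frobenius is the idea behind the Habiro ring of a number field \cite{GSWZ} and Wagner's Habiro cohomology \cite{Wa}. Proposition (\ref{prop:gluing}) below is an absolute form of that gluing.
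\end{rema}

\section{Prismatization over $\SL$}\label{sec:prismatization} We now extend the prismatization functor and prove that its cohomology is perfect. The formula is the one used in \cite{BL2} and \cite{Gu}. For a point $\xi\in W(R)$ of $\SL$, let $\overline{W}_n(R)$ be the cone of $\xi$ on $W_n(R)$, and put \[X^{\Prism_\Lambda}(R)=\lim_nX(\overline{W}_n(R)).\] The new feature is that no single ghost component relates $\overline{W}_n(R)$ to $R$ up to nilpotents.

\subsection{\'Etale localisation}

\begin{lemm}\label{lemm:etale} Suppose that $\xi\in W(R)$ is primitive and that $h_n(\xi)$ is nilpotent. Put $T=\Spec(R)$ and $\overline{T}_n=\Spec(W_n(R)/\xi)$.
\begin{enumerate}
\item If $n|n'$ then the closed immersion $\overline{T}_n\to\overline{T}_{n'}$ is surjective.
\item The categories of quasi-compact separated \'etale schemes over $T$ and over $\overline{T}_n$ are equivalent, compatibly with base change in $R$. The equivalence preserves affineness, open immersions and covers.
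\end{enumerate}
\end{lemm}
\begin{proof} Put $T_d=V(g_d(\xi))\subset T$ and $S=\coprod_{d|n}T_d$. The inclusions define an integral surjection $S\to T$. By (\ref{subsec:witt}), the ghost components define an integral surjection $S\to\overline{T}_n$.

Let $x,y:R\to k$ be geometric points with $x\circ g_d=y\circ g_e$ on $W_n(R)$. Evaluating on $V_a(1)$, for $a$ invertible in $k$, shows that $d$ and $e$ have the same largest divisor $m$ invertible in $k$. Evaluating on $V_m[r]$ then gives $x(r)^{d/m}=y(r)^{e/m}$ for all $r\in R$. So, assuming $d\leq e$, there are two possibilities:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $d=e$ and $x=y$;
\item $k$ has characteristic $p$, $e=dp^s$ with $s\geq1$, and $x=\Frob^s\circ y$.
\end{enumerate}
Conversely, in both cases $x\circ g_d=y\circ g_e$.

(i) A point $x$ of $T_e$, with $e|n'$, lies in $T_d$ for some $d|n$. By (\ref{subsec:points}), either $d=e$ or $d/e$ is a power of the characteristic. Hence $x\circ g_d$ and $x\circ g_e$ have the same kernel.

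(ii) Quasi-compact separated \'etale schemes satisfy effective descent along integral surjections (see \cite{Ry} and \cite[Tag 0BTP]{St}), and descent data for them ignore nilpotents. It therefore suffices to compare descent data on a family $(Y_d\to T_d)_{d|n}$ for the two covers.

For $e=dp^s$ with $s\geq1$, put $Z=(T_d\otimes\F_p)_{\mathrm{red}}=(T_e\otimes\F_p)_{\mathrm{red}}$. By (\ref{subsec:points}), a descent datum for $S\to T$ is a transitive system of isomorphisms $Y_d|_Z\isomto Y_e|_Z$. By (a) and (b), a descent datum for $S\to\overline{T}_n$ is a transitive system of isomorphisms $(\Frob^s)^*(Y_d|_Z)\isomto Y_e|_Z$. The relative Frobenius of an \'etale scheme is an isomorphism, so the two notions agree, functorially in $R$. The three properties listed can be tested after an integral surjective base change.
\end{proof}

\begin{coro}\label{coro:cech} The functor $X\mapsto X^{\Prism_\Lambda}$ preserves affine \'etale maps, affine open immersions, and finite covers by such maps. If $X$ is smooth and proper over $\Z[1/N]$ and $\xi\in W(R)$ is a point of $\SL[1/N]$, then there is a bounded below complex $C^\bullet$ of flat $R$-modules such that \[R\Gamma(X^{\Prism_\Lambda}_{R'},\mc{O})=C^\bullet\otimes_RR'\] for all $R$-algebras $R'$.
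\end{coro}
\begin{proof} Let $U\to X$ be affine and \'etale, and fix an $R$-point of $X^{\Prism_\Lambda}$. By (i) of (\ref{lemm:etale}), its lifts to $U^{\Prism_\Lambda}(R')$ are the sections of $U\times_X\overline{T}_n$ over $\Spec(W_n(R')/\xi)$. By (ii) these are the $R'$-points of an affine \'etale $R$-scheme. This gives the first claim.

Cover $X$ by finitely many affine opens which are \'etale over affine spaces. The stack $(\A^r)^{\Prism_\Lambda}_R=\Cone(\xi)^r$ is the quotient of $W^r_R$ by a flat affine group scheme. So the prismatization of each intersection of our opens has a flat cover whose \v{C}ech nerve is flat and affine over $R$. We take $C^\bullet$ to be the total \v{C}ech complex.
\end{proof}

\subsection{The cohomology of $X^{\Prism_\Lambda}$}

\subsubsection{Comparison maps}\label{subsec:comparison} Put $\HL(X)(R)=R\Gamma(X^{\Prism_\Lambda}_R,\mc{O})$. On $\Sigma_\Z$ this is $\HZ(X)$. On each copy of $\Sigma_p$ in (\ref{prop:local}) it is $H_{\Prism_p}(X)$, since there $\Cone(\xi)=\Cone(\xi_m)$.

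On $\Sigma^{(d)}$ the homomorphism $F_d:\Cone(\xi)\to\Cone(F_d\xi)$ induces a map \[\varphi^{(d)}:F_d^*\HZ(X)\to\HL(X).\] If $d=mp^k$ with $p\nmid m$, then its restriction to the $m$th copy of $\Sigma_p$ is $\varphi^k$. Where $d$ is invertible, $\varphi^{(d)}$ is an isomorphism. Indeed, $F_d$ is then the projection onto a direct factor of the ring $W$. The complementary factor has ghost components $g_e$ with $d\nmid e$, and $\xi$ is a unit there by (\ref{subsec:points}).

\begin{theo}\label{theo:perfect} Let $X$ be smooth and proper over $\Z[1/N]$. Then $\HL(X)$ is a perfect complex on $\SL[1/N]$. If the Hodge cohomology of $X$ is torsion-free, then its cohomology sheaves $\HL^i(X)$ are vector bundles whose formation commutes with base change.
\end{theo}
\begin{proof} We begin with base change. Let $C^\bullet$ be as in (\ref{coro:cech}) and let $\delta$ be the relative dimension of $X$. Over $R\otimes\Q$ and over $R/p^r$ we know from (\ref{subsec:gurney}) and (\ref{subsec:comparison}) that $\HL(X)$ is perfect and commutes with base change, and its fibres lie in degrees $[0,2\delta]$. Applying this to trivial square-zero extensions, we get $H^i(C^\bullet\otimes P)=0$ for $i>2\delta$ whenever the $R$-module $P$ is a $\Q$-vector space or is killed by a prime power. By taking colimits the same holds for all torsion modules. The exact sequence \[0\to P_{\mathrm{tors}}\to P\to P\otimes\Q\to P\otimes\Q/\Z\to0\] then gives the vanishing for all $P$ and all $i>2\delta+1$.

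For $j\geq2\delta+4$, the module of cycles $Z^j\subset C^j$ therefore satisfies $\mathrm{Tor}_1(Z^j,P)=H^{j-2}(C^\bullet\otimes P)=0$. So $\tau^{\leq j}C^\bullet$ is a bounded complex of flat modules, and the quotient of $C^\bullet$ by it is an acyclic complex of flat modules with flat cycles. Hence $C^\bullet\otimes_RR'$ computes the derived tensor product.

Next we prove perfectness. If $h_n(\xi)$ is nilpotent then $R$ has a finite filtration whose quotients are modules over $R'=\prod_{d|n}R/g_d(\xi)$. Thus $R\to R'$ is descendable, and perfectness can be checked over $R'$ \cite[\S 3.3]{Ma}. By (\ref{lemm:flat}) we may then assume that $g_d(\xi)=0$ and that $R$ is flat over $\Z$. It is enough to show that the cone $Q$ of $\varphi^{(d)}$ is perfect.

We have $Q[1/d]=0$, so $Q=\bigoplus_{p|d}Q_p$ with $Q_p[1/p]=0$. Write $d=mp^k$ with $p\nmid m$. The derived $p$-completion $\widehat{Q}$ of $Q_p$ is the cone of $\varphi^k$ over the $p$-completion $\widehat{R}$. It is perfect, and by (i) of (\ref{subsec:p-adic}) it is killed by a power of $\prod_{i<k}g_{mp^i}(\xi)$. Each factor of this product divides $p$ in $\widehat{R}$. This follows from (\ref{eq:ghosts}), since $g_d(\xi)=0$ and $w$ is a unit. So $\widehat{Q}[1/p]=0$, and therefore $Q_p=\widehat{Q}$. As $R$ and $\widehat{R}$ have the same perfect complexes supported on $p=0$, the complex $Q_p$ is perfect over $R$.

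For the last claim we may assume that $R$ is local and flat over $\Z$. Represent $\HL(X)(R)$ by a minimal complex of free modules, and let $b_i=\dim H^i_{\dR}(X_\Q)$. The geometric closed fibre is Hodge or de Rham cohomology, so the hypothesis shows that the $i$th term has rank at most $b_i$. Over $R\otimes\Q$ the $i$th cohomology module is locally free of rank $b_i$. So the ranks are equal to $b_i$ and the differentials vanish over $R\otimes\Q$, and hence over $R$.
\end{proof}

\section{Maps of vector bundles and the crystalline Frobenius}\label{sec:maps} In this section $X$ and $Y$ are smooth and projective over $\Z[1/N]$, with torsion-free Hodge cohomology. We fix $i$ and write \[\mc{H}_X=\HL^i(X),\qquad H_X=H^i_{\dR}(X_\Q),\qquad E=\Hom(H_X,H_Y).\] For $p\nmid N$ the crystalline Frobenius $\varphi_p$ acts on $E\otimes\Q_p$ by conjugation.

\subsection{Two comparisons with de Rham cohomology} De Rham cohomology appears once in (\ref{subsec:gurney}) and once in (\ref{subsec:p-adic}). We first check that the two identifications agree.

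\begin{lemm}\label{lemm:compatible} Let $R$ be a finite flat $\Z_p$-algebra and let $\eta\in W^{(p)}(R)$ define a point of $\Sigma_\Z$. Suppose that $F\eta=pw$ with $w$ a unit, so that $(F^*\mc{H}_X)(R)=H^i_{\dR}(X)\otimes R$. After inverting $p$, the map \[\varphi:H^i_{\dR}(X)\otimes R\to\mc{H}_X(R)\] is the one induced by $\can:H_X\to\Rees(H_X)$.
\end{lemm}
\begin{proof} Put $t=g_1(\eta)$ and $\kappa=\eta-Vw$. Then $\kappa\in W^{(p)}[F](R)$, so $t$ has divided powers. The identity of $W^{(p)}$ and the map $x\mapsto(\kappa x,V(w)x)$ define a morphism $\Cone(\eta)\to\Cone(\mc{Q})$. Since $V(w)x=V(w\cdot Fx)$, its composite with the map $F$ in (iii) of (\ref{subsec:p-adic}) is the Frobenius $\Cone(\eta)\to\Cone(F\eta)=\Cone(p)$. Since $\kappa x$ depends only on $g_1(x)$, its composite with $g_1$ factors as \begin{equation}\Cone(\eta)\stackrel{g_1}{\longrightarrow}\Cone(t:\Ga\to\Ga)\longrightarrow\Cone(\Ga^\sharp\to\Ga).\label{eq:factor}\end{equation} Thus, over $\Spf(R)$, the map $\varphi$ is pull-back along (\ref{eq:factor}).

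This pull-back can be written down before $p$-completion. Choose $r>\dim X_\Q$ with $t^r=0$. Let $\Spec(B)\subset X_{\Z_p}$ be an affine open, let $J$ be the kernel of $B^{\otimes(\bullet+1)}\to B$, and let $P^\bullet$ be the divided power envelope of $J$. On the \v{C}ech nerves of the covers by $\Spec(B)$, the second arrow of (\ref{eq:factor}) is given by the map of $B^{\otimes(\bullet+1)}$-algebras \[P^\bullet\to B^{\otimes(\bullet+1)}[t,t^{-1}J]\otimes_{\Z_p[t]}R\] (see \cite[2.2.8]{Gu} for the target). There is only one such map, because the target is torsion-free, and it kills the $r$th step of the divided power filtration. By the filtered Poincar\'e lemma \cite{BO}, the complex $P^\bullet/\Fil^r$ computes the de Rham cohomology of $B$. We obtain a map \[\alpha:R\Gamma_{\dR}(X_{\Z_p})\to\HZ(X)(R).\] Its source and target are $p$-complete, so $\alpha=\varphi$. After inverting $p$ it is induced by the inclusion of $B^{\otimes(\bullet+1)}$ in its $J$-adic Rees algebra, which is $\can$ under the identification of \cite[2.3.2]{Gu}.
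\end{proof}

\subsection{The gluing relation} Let $s:\mc{H}_X\to\mc{H}_Y$ be a map of vector bundles on $\SL[1/N]$, and let $d$ be prime to $N$. Over $\Sigma^{(d)}_\Q$, the isomorphism $\varphi^{(d)}$ identifies $s$ with a map $\Rees(H_X)\to\Rees(H_Y)$. This is the same as an element \[s_d\in\Fil^0E.\]

\begin{prop}\label{prop:gluing} For all $p\nmid N$ we have $s_d=\varphi_p(s_{dp})$ in $E\otimes\Q_p$. In particular, the map $s\mapsto s_1$ is injective.
\end{prop}
\begin{proof} Fix $m$ prime to $pN$ and work on the $m$th copy of $\Sigma_p$. Let $\mc{M}$ be the module of maps $\mc{H}_X\to\mc{H}_Y$ on $\Sigma_p$ with poles of finite order along finitely many of the divisors $g_{p^j}=0$, tensored with $\Q$. By (i) of (\ref{subsec:p-adic}), the formula $v\mapsto\varphi\circ F^*v\circ\varphi^{-1}$ defines an injective $\Q_p$-linear endomorphism $\varphi$ of $\mc{M}$. Restriction to the point $\xi=p$ is a map \[c:\mc{M}\to E\otimes\Q_p\qquad\text{with}\qquad c\circ\varphi=\varphi_p\circ c.\]

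By Dwork's lemma $[p^2]=py$, where $y\in W^{(p)}(\Z_p)$ has first ghost component $p$. So if $R$ is $p$-complete and $x\in p^2R$, then $p-[x]$ is $p$ times a unit. The corresponding point of $\Sigma_p$ is isomorphic to the point $\xi=p$, and $v\in\mc{M}$ restricts there to $c(v)\otimes1$. Apply this to the injection $\Z_p[[u]]\to\Z_p\langle u/p^2\rangle$. By (ii) of (\ref{subsec:p-adic}) we find that $c$ is injective. Hence $\mc{M}$ has finite dimension and $\varphi$ is bijective on it.

Now let $d=mp^k$ and write $s=\varphi^{k+1}(v)$ with $v\in\mc{M}$. This means that \begin{equation}s\circ\varphi^{k+1}=\varphi^{k+1}\circ(F^{k+1})^*v,\label{eq:intertwine}\end{equation} an equality of maps with poles only along $g_{p^j}=0$ for $j>k$. Choose $r>i$, put $t=p-u^{p^k}$, and consider the finite flat $\Z_p$-algebra \[R=\Z_p[u,t/p]\subset\Q_p[u]/(t^r).\] Let $\xi\in W(R)$ have $m$th factor $p-[u]$ and all other factors $1$. This is a point of $\Sigma^{(d)}$ with $g_d(\xi)=t$. The point $F_d\xi$ of $\Sigma_\Z$ is given by $\eta=p-[u^{p^k}]$.

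Since $u^{p^{k+1}}\in p^2R$, the element $F\eta$ is $p$ times a unit. So $(F^{k+1})^*v$ restricts to $c(v)\otimes1$ over $R[1/p]$, and by (\ref{lemm:compatible}) the map $\varphi^{k+1}$ restricts to $\varphi^{(d)}\circ\can$. As $\varphi^{(d)}$ is invertible over $R[1/p]$, equation (\ref{eq:intertwine}) becomes $\can\circ s_d=\can\circ c(v)$. Since $r>i$ we conclude that \begin{equation}s_{mp^k}=c(v)=\varphi_p^{-k-1}(c(s)).\label{eq:nodes}\end{equation} This proves the relation. It follows that $s_1$ determines all the $s_d$, and these determine $s$ by (\ref{lemm:flat}).
\end{proof}

\begin{coro}\label{coro:roots} Let $U\subset E$ be the $\Q$-span of the $s_d$. Then $U$ is stable under $\varphi_p$ for every $p\nmid N$. There is an integer $\nu\geq1$, independent of $p$, such that $\varphi_p^\nu$ is unipotent on $U$.
\end{coro}
\begin{proof} By (\ref{prop:gluing}) the finite-dimensional space $U$ is stable under $\varphi_p^{-1}$, and hence under $\varphi_p$. So the characteristic polynomial of $\varphi_p$ on $U$ has rational coefficients. Its roots are quotients of two Weil $p$-numbers of weight $i$ \cite{De, KM}. They therefore have absolute value one at every place not above $p$.

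The filtered $\varphi$-module $E\otimes\Q_p$ comes from a crystalline representation \cite{Fa2}, so it is weakly admissible. As $U\subset\Fil^0E$, every $\varphi_p$-stable subspace of $U\otimes\Q_p$ has non-negative Hodge number, and so has non-negative Newton number. Thus all slopes on $U\otimes\Q_p$ are non-negative, and the characteristic polynomial has integer coefficients. By Kronecker's theorem its roots are roots of unity. Their degrees are at most $\dim E$, so their orders are bounded.
\end{proof}

\begin{theo}\label{theo:l-adic} If $\mc{H}_X$ and $\mc{H}_Y$ are isomorphic then there is a number field $K$ such that, for every $\ell$, the representations $H^i(X_{\Qb},\Q_\ell)$ and $H^i(Y_{\Qb},\Q_\ell)$ of $\Gal(\Qb/K)$ have isomorphic semisimplifications.
\end{theo}
\begin{proof} Let $s$ be an isomorphism. By (\ref{coro:roots}), the isomorphism $s_1$ intertwines the semisimple parts of $\varphi_p^\nu$ on $H_X\otimes\Q_p$ and $H_Y\otimes\Q_p$, for all $p\nmid N$. Fix $\ell$. By \cite{KM} and Chebotarev's theorem, every $\nu$th power in $\Gal(\Qb/\Q)$ has the same trace in the two representations. The image of the Galois group in their direct sum is a compact $\ell$-adic Lie group, and the $\nu$th powers in such a group contain an open subgroup. So the traces agree on $\Gal(\Qb/K)$ for some $K$. Traces of Frobenius elements are independent of $\ell$, so the same $K$ works for all $\ell$.
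\end{proof}

\section{Algebraic classes and subvarieties of the reduction}\label{sec:transcendence} To go further for abelian schemes we need to understand algebraic maps which commute with a power of Frobenius. Fix an embedding $\Qb\subset\Qb_p$. If $C$ is an abelian variety over $\Qb$ with good reduction $C_0$, we identify $H^1_{\dR}(C)\otimes\Qb_p$ with the rigid cohomology of $C_0$. This is functorial in $C$, and for abelian schemes over $\Z_p$ it is the usual comparison with crystalline cohomology \cite[\S 1]{Be}.

\subsection{A lifting theorem}

\subsubsection{The zero estimate}\label{subsec:zero} We use the following case of \cite[Th\'eor\`eme 2.1]{Ph}. Let $G$ be a connected commutative algebraic group of dimension $n$ over $\Qb$, embedded in a projective space, and let $\mathfrak{u}\subset\Lie G$ be a subspace. There is a constant $c$ with the following property. If a form of degree $L$ is non-zero on $G$ and vanishes at the origin to order greater than $nT$ along $\mathfrak{u}$, then some connected algebraic subgroup $H\neq G$ satisfies \[T^{\dim\mathfrak{u}/(\mathfrak{u}\cap\Lie H)}\leq c\,L^{n-\dim H}.\]

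\begin{theo}\label{theo:lifting} Let $B_0\subset C_0$ be an abelian subvariety, and let $\omega\in H^1_{\dR}(C/\Qb)$ be a class whose restriction to $B_0$ is zero. Then $\omega$ vanishes on an abelian subvariety $C'\subset C$ whose reduction contains $B_0$.
\end{theo}
\begin{proof} Let $C'$ be the largest abelian subvariety on which $\omega$ vanishes. The class $\omega$ descends to $C/C'$, where it vanishes on the image of $B_0$. So we may assume that $C'=0$, and we must show that $B_0=0$. Put $g=\dim C$ and $b=\dim B_0$, and suppose that $b>0$. All algebraic data below are defined over one number field, and the constants $c_1, c_2,\ldots$ are positive and independent of the parameters $L$ and $j$.

\emph{Step 1: a horizontal section.} The class $\omega$ defines a $\Ga$-torsor $G\to C$ with an integrable connection. After a choice of origin, $G$ is a commutative extension of $C$ by $\Ga$. The connection is translation invariant, since any two connections differ by a global $1$-form on $C$. It is therefore given by a hyperplane $\mathfrak{u}\subset\Lie G$. A connected subgroup $H$ with $\Lie H\subset\mathfrak{u}$ is a horizontal section over an abelian subvariety of $C$, and $\omega$ vanishes on that subvariety. Hence any such $H$ is zero.

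The rigid cohomology of $B_0$ is the de Rham cohomology of its tube $]B_0[$ in the rigid space attached to $C$. So the hypothesis says that $G$ has a horizontal analytic section $\sigma$ over $]B_0[$. We normalise it by $\sigma(0)=0$. Its germ at the origin is the formal subgroup with Lie algebra $\mathfrak{u}$.

\emph{Step 2: a model of a smaller tube.} Let $\mc{O}_1$ be the integers of a finite extension of $\Q_p$ containing our number field, over which $C$ has an abelian model $\mc{C}$ and $B_0$ is defined. Let $\mc{O}=\mc{O}_1[\varpi]$, where $\varpi^2$ is a uniformiser of $\mc{O}_1$. Locally on $\mc{C}$, choose functions $f_1,\ldots,f_{g-b}$ over $\mc{O}_1$ which cut out $B_0$ in $C_0$. Let $\mc{T}$ be the dilatation of $\mc{C}_{\mc{O}}$ along $B_0$. This is the smooth $\mc{O}$-scheme obtained locally by adjoining $y_i=f_i/\varpi$. The generic fibre of its completion $\widehat{\mc{T}}$ is the quasi-compact part $|f_i|\leq|\varpi|$ of $]B_0[$.

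The ideal $J=(\varpi,y_1,\ldots,y_{g-b})$ does not depend on the choice of the $f_i$. It defines a regular immersion $B_0\to\mc{T}$. The bundle $J/J^2$ is an extension of the conormal bundle of $B_0$ in $C_0$, which is trivial, by $\mc{O}_{B_0}$. So $\mc{O}_{\mc{T}}/J^j$ is an iterated extension of $\binom{j+g-b}{g-b+1}$ copies of $\mc{O}_{B_0}$. For an ample line bundle $\mc{L}$ on $\mc{C}$ it follows that \begin{equation}\operatorname{length}_{\mc{O}}H^0(\mc{T},\mc{L}^L/J^j\mc{L}^L)\leq c_1L^bj^{g-b+1}.\label{eq:length}\end{equation}

\emph{Step 3: a non-zero determinant.} Let $\mc{V}$ be the rank two bundle on $C$ of affine linear functions on $G$. Taking $\mc{L}$ sufficiently ample, a basis $e_0,\ldots,e_a$ of $H^0(C,\mc{L}\otimes\mc{V})$ embeds $G$ in $\mathbf{P}^a$. After multiplying the $e_i$ by a power of $p$, the $\sigma^*e_i$ are sections of $\mc{L}$ on $\widehat{\mc{T}}$. Choose parameters $x=(x_1,\ldots,x_g)$ and a generator of $\mc{L}$ along the zero section of $\mc{C}$, all defined over the number field. Then the $\sigma^*e_i$ expand as power series $z_i(x)$ with coefficients in that field.

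For $L$ large, choose monomials of degree $L$ which form a basis for the forms of degree $L$ restricted to $G$. Their number $D$ satisfies $c_2L^{g+1}\leq D\leq c_3L^{g+1}$. Apply (\ref{subsec:zero}). The subgroup $H=0$ gives $T^g\leq cL^{g+1}$. Any other $H$ has $\Lie H\not\subset\mathfrak{u}$, and so gives $T^{g+1-\dim H}\leq cL^{g+1-\dim H}$. Therefore, with \[M=\lceil c_4L^{1+1/g}\rceil,\] no non-trivial combination of our monomials in the $z_i(x)$ vanishes to order $M$. The matrix of their coefficients of degree less than $M$ thus has a non-zero $D\times D$ minor $\Delta$.

\emph{Step 4: an upper bound.} Let $v$ be the valuation with $v(\varpi)=1$. Each $z_i$ has the form $a_i+b_iz$, where $a_i$ and $b_i$ are algebraic power series and $z$ is a primitive of a closed algebraic $1$-form. So the $z_i$ converge near the origin at every archimedean place. By Eisenstein's theorem there is an integer $N_0$ such that $N_0^{k+1}k!$ is a denominator for their coefficients of degree $k$.

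It follows that the entries of our matrix have the common denominator $N_0^{M+L}M!$, and that their conjugates have absolute value at most $c_5^{M+L}$. The product formula gives \begin{equation}v(\Delta)\leq c_6DM\log M.\label{eq:upper}\end{equation}

\emph{Step 5: a lower bound.} Substitute $x=\varpi^2x'$. Since $0\in B_0$, each $f_i$ becomes divisible by $\varpi^2$. So we obtain a map $\Spf(\mc{O}[[x']])\to\widehat{\mc{T}}$ which sends $J$ into $(\varpi)$. Let $\Theta:\mc{O}^D\to\mc{O}^D$ send a combination of our monomials to its coefficients in $x'$, at the $D$ exponents selected by $\Delta$. Then $v(\det\Theta)\leq v(\Delta)+2DM$.

The reduction of $\Theta$ modulo $\varpi^j$ factors through the module in (\ref{eq:length}). On the other hand, the cokernel of this reduction has length at most $v(\det\Theta)$. Therefore \begin{equation}Dj-c_1L^bj^{g-b+1}\leq v(\Delta)+2DM.\label{eq:lower}\end{equation} Because $b>0$, there is a real number $\theta>1+1/g$ with $(g-b)\theta<g-b+1$. Take $j=\lfloor L^\theta\rfloor$. Then $L^bj^{g-b}=o(D)$ and $M\log M=o(j)$. For large $L$ the inequalities (\ref{eq:upper}) and (\ref{eq:lower}) contradict each other.
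\end{proof}

\begin{rema}\label{rema:transcendence} The statement of (\ref{theo:lifting}) is modelled on W\"ustholz's analytic subgroup theorem \cite{Wu}, with $B_0$ in the role of a period. The determinant is an interpolation determinant in the sense of Laurent \cite{La}. Counting sections on infinitesimal neighbourhoods is a standard tool in algebraization, as in \cite{Bost}. Step 1 goes back to Coleman's theory of integration, and rigid functions of this kind on the tube of a graph of Frobenius are used by Dogra--Saha \cite{DS}.
\end{rema}

\subsection{Powers of Frobenius}

\begin{coro}\label{coro:commutant} Let $C$ be an abelian scheme over $\Z[1/N]$, let $H=H^1_{\dR}(C_{\Qb})$ and let $\nu\geq1$. There is a prime $p\nmid N$ such that every $\Qb$-linear endomorphism of $H$ commuting with $\varphi_p^\nu$ comes from $\mc{D}=\End(C_{\Qb})\otimes\Qb$.
\end{coro}
\begin{proof} Write $H=\bigoplus_\lambda H_\lambda\otimes S_\lambda$, where the $S_\lambda$ are the simple $\mc{D}$-modules, and put $r=\sum\dim H_\lambda$. Let $G^\circ$ be the identity component of the $\ell$-adic monodromy group of $C$. By Faltings's theorem \cite{Fa} we have $H^1(C_{\Qb},\Qb_\ell)=\bigoplus V_\lambda\otimes S_\lambda$, where the $V_\lambda$ are pairwise non-isomorphic irreducible representations of $G^\circ$ and $\dim V_\lambda=\dim H_\lambda$.

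The $V_\lambda$ are minuscule \cite[Corollary 5.11]{Pi}, so the weights of each form a single Weyl orbit. Hence $\bigoplus V_\lambda$ has $r$ distinct weights. The elements of $G^\circ$ whose $\nu$th power has $r$ distinct eigenvalues thus form a non-empty open set. By Chebotarev's theorem this set contains a Frobenius element at some $p\nmid N\ell$. For this $p$, the operator $\pi=\varphi_p^\nu$ commutes with $\mc{D}$ and acts on $\bigoplus H_\lambda\otimes\Qb_p$ with distinct eigenvalues.

An endomorphism of $H$ commuting with $\pi$ therefore preserves each $H_\lambda\otimes S_\lambda$. In a basis of $S_\lambda$ it is a matrix of endomorphisms of $H_\lambda$ commuting with $\pi$, and we must show that these are scalars. If one is not, then it has an eigenspace $0\neq H'\subsetneq H_\lambda$, defined over $\Qb$, with $H'\otimes\Qb_p$ stable under $\pi$. Let $P=\sum_{i=0}^ka_iT^i$ be the characteristic polynomial of $\pi$ on $H'\otimes\Qb_p$. It has algebraic coefficients, and $P(\pi)$ kills $H'$ but does not kill $H_\lambda$.

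Fix a non-zero $y\in S_\lambda$. For $h\in H_\lambda$ put \[\omega(h)=(a_ih\otimes y)_{0\leq i\leq k}\in H^{k+1}=H^1_{\dR}(C^{k+1}_{\Qb}).\] Let $B_0$ be the image of $(1,\Frob^\nu,\ldots,\Frob^{k\nu}):C_0\to C_0^{k+1}$. The restriction of $\omega(h)$ to $B_0\cong C_0$ is $P(\pi)h\otimes y$. Applying (\ref{theo:lifting}) for some non-zero $h\in H'$, we obtain an abelian subvariety $C'\subset C^{k+1}_{\Qb}$ on which $\omega(h)$ vanishes and whose reduction contains $B_0$.

By Poincar\'e reducibility, the kernel of $H^{k+1}\to H^1_{\dR}(C')$ is the image of an idempotent matrix over $\mc{D}$. It is therefore stable under $\End(H_\lambda)$, and so contains $\omega(h)$ for all $h\in H_\lambda$. All of these classes then vanish on $B_0$, so $P(\pi)$ kills $H_\lambda$. This is a contradiction.
\end{proof}

\section{The Tate theorem}\label{sec:tate} Let $A$ and $B$ be abelian schemes over $\Z[1/N]$. Let $K$ be the field of definition of $\Hom(A_{\Qb},B_{\Qb})$. It is a finite Galois extension of $\Q$ unramified outside $N$. We put \[K'=K\cap\Q^{\ab},\qquad O=\mc{O}_{K'}[1/N],\qquad\Gamma=\Gal(K'/\Q),\] so that $\Hom(A_{\Q^{\ab}},B_{\Q^{\ab}})=\Hom(A_O,B_O)$.

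\subsection{Maps from abelian extensions} The first step uses the link between abelian number fields and $\Lambda$-rings studied in \cite{BdS}.

\begin{lemm}\label{lemm:abelian} Over $\SL[1/N]$ there is a $\Gamma$-equivariant isomorphism \[\Spec(O)\times\SL[1/N]\isomto\Spec(O)^{\Prism_\Lambda}.\] Over $(\Sigma_\Z)_\Q$ it is inverse to the map induced by $g_1$.
\end{lemm}
\begin{proof} By (\ref{lemm:etale}) the target is a $\Gamma$-torsor. The Artin symbols $\psi_p$ are commuting Frobenius lifts on $O$. By Dwork's lemma there is then a homomorphism $O\to W_{(N)}(O)$ with ghost components $\psi_n$, and it is $\Gamma$-equivariant because $\Gamma$ is abelian. For an $O$-algebra $R$ this makes $W_{(N)}(R)$ an $O$-algebra. By (\ref{subsec:component}) we get a map of $\Gamma$-torsors, which must be an isomorphism. The last claim holds because $\psi_1$ is the identity.
\end{proof}

\subsubsection{} Prismatization commutes with products of flat schemes, so $\HL^1(A_O)=\HL^1(A)\otimes O$. A homomorphism $a:A_O\to B_O$ therefore induces an element of $\Hom(\HL^1(B),\HL^1(A))\otimes O$. Its component at $d=1$ is the pull-back $a^*$ on de Rham cohomology. Since $s\mapsto s_1$ is injective, this construction is additive in $a$. We obtain an $O$-linear and $\Gamma$-equivariant map \[\rho:\Hom(A_O,B_O)\otimes_\Z O\to\Hom(\HL^1(B),\HL^1(A))\otimes_\Z O.\]

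\subsection{The main theorem}

\begin{theo}\label{theo:tate} The map $\rho$ is an isomorphism. Consequently, \[(\Hom(A_O,B_O)\otimes_\Z O)^\Gamma\isomto\Hom(\HL^1(B),\HL^1(A)).\] The maps commuting with $\varphi$ at every $p\nmid N$ correspond to $\Hom(A,B)[1/N]$.
\end{theo}
\begin{proof} Let $a_1,\ldots,a_r$ be a basis of $\Hom(A_K,B_K)$. By comparison with singular cohomology, the maps $a_j^*$ are linearly independent over $\Qb$. Hence $\rho$ is injective.

Next we show that $\rho\otimes\Q$ is surjective. Let $s:\HL^1(B)\to\HL^1(A)$ be any map. The Frobenius of an abelian variety over $\F_p$ is semisimple, so (\ref{coro:roots}) shows that $s_1$ commutes with $\varphi_p^\nu$ for all $p\nmid N$. Applying (\ref{coro:commutant}) to $A\times B$, we find that \[s_1=\sum_jx_ja_j^*\] with $x_j\in\Qb$. In fact $x_j\in K$, since $s_1$ and the $a_j^*$ are defined over $K$.

Let $\mathfrak{p}$ be a prime of $K$ above $p\nmid N$. Each $a_j^*$ is fixed by the semilinear Frobenius $\varphi_p\otimes\Frob_{\mathfrak{p}}$, and so \begin{equation}\varphi_p(s_1)=\sum_j\Frob_{\mathfrak{p}}(x_j)\,a_j^*.\label{eq:artin}\end{equation} By (\ref{coro:roots}) the left side is a rational map, which does not depend on $\mathfrak{p}$. Thus $\Frob_{\mathfrak{p}}(x_j)$ depends only on $p$. By Chebotarev's theorem, conjugate elements of $\Gal(K/\Q)$ act in the same way on $x_j$. In particular $\sigma\tau(x_j)=\tau\sigma(x_j)$ for all $\sigma$ and $\tau$.

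As $s_1$ is rational, the element $\sum a_j\otimes x_j$ is Galois invariant. So the $\Q$-span of the $x_j$ is Galois stable, and we have just seen that the action on it is abelian. Hence $x_j\in K'$. Invariance under $\Gal(K/K')$ now shows that $\sum a_j\otimes x_j$ lies in $\Hom(A_O,B_O)\otimes K'$. By (\ref{prop:gluing}) its image under $\rho\otimes\Q$ is $s$.

The target of $\rho$ is torsion-free, again by (\ref{prop:gluing}). It therefore remains to show that $\rho$ is injective modulo each maximal ideal $\mathfrak{p}$ of $O$. Evaluate at the prism $A_{\mathrm{inf}}$ on the first copy of $\Sigma_p$, and map $O$ to $A_{\mathrm{inf}}$ using $\mathfrak{p}$. By (iv) of (\ref{subsec:p-adic}), it suffices to see that \[\Hom(A_O,B_O)\otimes\mathbf{C}_p^\flat\to\Hom\bigl(H^1(B_{\mathbf{C}_p},\F_p),H^1(A_{\mathbf{C}_p},\F_p)\bigr)\otimes\mathbf{C}_p^\flat\] is injective for every embedding of $O$ in $\mathbf{C}_p$. This holds because a homomorphism which kills $A[p]$ is divisible by $p$.

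Finally, the map $c$ in the proof of (\ref{prop:gluing}) is injective. So by (\ref{eq:nodes}), the map $s$ commutes with $\varphi$ at every $p\nmid N$ exactly when $s_1$ is fixed by every $\varphi_p$. By (\ref{eq:artin}) this says that the $x_j$ are rational, which means that $s\in\Hom(A,B)[1/N]$.
\end{proof}

Call two vector bundles \emph{isogenous} if there are maps in both directions whose composites are multiplication by a non-zero integer.

\begin{coro} The bundles $\HL^1(A)$ and $\HL^1(B)$ are isogenous if and only if $A$ and $B$ are isogenous over $\Q^{\ab}$.
\end{coro}
\begin{proof} By (\ref{theo:tate}), the spaces $\Hom(A_O,B_O)\otimes\Q$ and $\Hom(\HL^1(B),\HL^1(A))\otimes\Q$ are two $\Q$-forms of the same $K'$-vector space. The invertible elements form a Zariski open subset, so one form contains such an element if and only if the other does. The inverse of a Galois invariant element is Galois invariant, so we conclude by applying (\ref{theo:tate}) with $A$ and $B$ exchanged.
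\end{proof}

\begin{rema}\label{rema:sigma-z} The passage from $\Sigma_\Z$ to $\SL$ is needed for these results. Let $K_1/\Q$ be a non-abelian Galois extension unramified outside $N$. Then $\Spec(\mc{O}_{K_1}[1/N])^{\Prism_\Z}$ is the constant torsor, by \cite[5.1.1]{Gu}. It follows that the Weil restriction of $A_{K_1}$ and the power $A^{[K_1:\Q]}$ have isomorphic bundles $H^1$ on $\Sigma_\Z$. If $\End(A_{\Qb})=\Z$ then they are not isogenous over $\Q^{\ab}$.
\end{rema}

\begin{rema} Theorem (\ref{theo:tate}) suggests that in every degree the maps $\HL^i(X)\to\HL^i(Y)$ should be given, after tensoring with $\Q^{\ab}$, by algebraic correspondences defined over $\Q^{\ab}$. We do not prove this. In higher degrees our results are (\ref{coro:roots}) and (\ref{theo:l-adic}).
\end{rema}

\begin{thebibliography}{GSWZ}

\bibitem[An]{An} Y. Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses 17, SMF, 2004.

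\bibitem[ABB]{ABB} F. Andreatta, L. Barbieri-Viale and A. Bertapelle, \emph{Ogus realization of 1-motives}, arXiv:1610.04341.

\bibitem[Be]{Be} P. Berthelot, \emph{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997).

\bibitem[BO]{BO} P. Berthelot and A. Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[Bh]{Bh} B. Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, Princeton, 2022.

\bibitem[BL1]{BL1} B. Bhatt and J. Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BL2]{BL2} B. Bhatt and J. Lurie, \emph{The prismatization of $p$-adic formal schemes}, arXiv:2201.06124.

\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[Bor]{Bo} J. Borger, \emph{The basic geometry of Witt vectors, I: the affine case}, Algebra Number Theory 5 (2011).

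\bibitem[BdS]{BdS} J. Borger and B. de Smit, \emph{Galois theory and integral models of $\Lambda$-rings}, Bull. Lond. Math. Soc. 40 (2008).

\bibitem[Bos]{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil, I}, Publ. Math. IH\'ES 43 (1974).

\bibitem[DS]{DS} N. Dogra and A. Saha, \emph{Arithmetic jet spaces and the unramified Zilber--Pink conjecture for subvarieties of abelian varieties}, arXiv:2610.17325.

\bibitem[Dr]{Dr} V. Drinfeld, \emph{Prismatization}, arXiv:2005.04746.

\bibitem[Fa1]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[Fa2]{Fa2} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins University Press, 1989.

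\bibitem[FF]{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[GSWZ]{GSWZ} S. Garoufalidis, P. Scholze, C. Wheeler and D. Zagier, \emph{The Habiro ring of a number field}, arXiv:2412.04241.

\bibitem[Gu]{Gu} L. Gurney, \emph{Prismatization over $\Z$}, arXiv:2301.12392.

\bibitem[Ha]{Ha} K. Habiro, \emph{Cyclotomic completions of polynomial rings}, Publ. Res. Inst. Math. Sci. 40 (2004).

\bibitem[KM]{KM} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[La]{La} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991).

\bibitem[Ma]{Ma} A. Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).

\bibitem[Og]{Og} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in Lecture Notes in Math. 900, Springer, 1982.

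\bibitem[Ph]{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986); errata, 115 (1987).

\bibitem[Pi]{Pi} R. Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. reine angew. Math. 495 (1998).

\bibitem[Ry]{Ry} D. Rydh, \emph{Submersions and effective descent of \'etale morphisms}, Bull. Soc. Math. France 138 (2010).

\bibitem[St]{St} The Stacks project authors, \emph{The Stacks project}.

\bibitem[Ta]{Ta} Y. Tang, \emph{Cycles in the de Rham cohomology of abelian varieties over number fields}, Compos. Math. 154 (2018).

\bibitem[Wa]{Wa} F. Wagner, \emph{$q$-Hodge complexes over the Habiro ring}, preprint, 2025.

\bibitem[W\"u]{Wu} G. W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. 129 (1989).

\end{thebibliography}

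\end{document}
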